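\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{cite}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\ve}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Keller--Segel Blow-Up Without Symmetry]{Finite-Time Blow-Up Without Symmetry in the Three-Dimensional Keller--Segel System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite-time blow-up is established for the fully parabolic Keller--Segel system in arbitrary smooth bounded domains of $\R^3$, without any symmetry of the data. For small mass, every solution of sufficiently negative energy blows up. For every mass, the initial values leading to blow-up contain an open and dense set in the topology of $L_p\times H^1$, $1<p<6/5$. The proof is based on a sublinear bound for the energy in terms of its dissipation. The main step is a sharp estimate for densities that concentrate along curves.
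\end{abstract}

\keywords{Keller--Segel system; finite-time blow-up; nonradial solutions; energy--dissipation inequality}
\subjclass[2020]{35B44; 35K51; 35K58; 35Q92}

\maketitle

\section{Introduction}\label{Sec1}

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary and outer unit normal $\nu$. This paper is concerned with singularities of the fully parabolic Keller--Segel system \cite{KS70}
\begin{subequations}\label{KS}
\begin{align}
\partial_tu&=\dv(\nabla u-u\nabla v)\,,&&t>0\,,\quad x\in\Omega\,,\\
\partial_tv&=\Delta v-v+u\,,&&t>0\,,\quad x\in\Omega\,,\label{KSv}\\
\partial_\nu u&=\partial_\nu v=0\,,&&t>0\,,\quad x\in\partial\Omega\,,
\end{align}
\end{subequations}
with initial values in
$$
\X:=\big\{(u^0,v^0)\in L_2(\Omega)\times H^1_4(\Omega)\,:\,u^0\ge0\,,\ v^0\ge0\,,\ u^0\ne0\big\}\,.
$$
By a theorem of Matioc and Walker \cite[Theorem~5.1, Remarks~5.2~(b)]{MW}, problem \eqref{KS} has a unique maximal solution $(u,v)\in C([0,t^+),L_2(\Omega)\times H_4^1(\Omega))$. It is smooth on $(0,t^+)\times\bar\Omega$, and
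\begin{equation}\label{alt}
t^+<\infty\quad\Longrightarrow\quad\limsup_{t\nearrow t^+}\|u(t)\|_{L_p}=\infty\quad\text{for every }p>3/2\,.
\end{equation}
Our aim is to prove that the case $t^+<\infty$ occurs in every domain, for every mass, and for a large set of initial values.

We recall the standard properties of solutions. The maximum principle gives $u>0$ and $v\ge0$ for $t>0$, and integration gives
\begin{equation}\label{mass}
\|u(t)\|_{L_1}=\|u^0\|_{L_1}\,,\qquad \|v(t)\|_{L_1}\le\max\{\|u^0\|_{L_1},\|v^0\|_{L_1}\}\,.
\end{equation}
The energy and its dissipation,
\begin{align*}
\cF(u,v)&:=\int_\Omega\Big(u\log u-uv+\frac12|\nabla v|^2+\frac12v^2\Big)\,\rd x\,,\\
\cD(u,v)&:=\int_\Omega\Big(|\Delta v-v+u|^2+u\,|\nabla(\log u-v)|^2\Big)\,\rd x\,,
\end{align*}
are related by
\begin{equation}\label{EI}
\frac{\rd}{\rd t}\cF(u(t),v(t))=-\cD(u(t),v(t))\,,\qquad 0<t<t^+\,.
\end{equation}

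For parabolic-elliptic simplifications of \eqref{KS}, blow-up is well understood, also without symmetry; see e.g. \cite{JL92,Bi95,Na01,LSZ26}. Much less is known for the fully parabolic system. Herrero and Vel\'azquez \cite{HV97} constructed particular radial blow-up solutions in a disk. Horstmann and Wang \cite{HW01} obtained unbounded solutions in general planar domains, but their argument does not decide whether $t^+$ is finite. The same is true of the radial solutions of \cite{Wi10} in higher dimensions.

The result closest to ours is due to Winkler \cite{Wi13}. In a ball of $\R^n$, $n\ge3$, he showed that radial solutions of sufficiently negative energy blow up in finite time. He also showed that the corresponding data are dense among positive radial functions in $L_p\times H^1$ for $1<p<2n/(n+2)$. The core of his proof is an inequality $-\cF\le C(1+\cD)^\vartheta$ with $\vartheta<1$. It depends on a pointwise bound for $v$ away from the origin, which is a consequence of the symmetry. For subsequent work on radial solutions we refer to \cite{CS12,Mi20,MLL26}, and for a recent blow-up criterion in higher dimensions to \cite{LZ26}. To our knowledge, neither an energy criterion nor the density of blow-up data has been obtained for \eqref{KS} without symmetry.

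Our first main result provides both in three dimensions.

\begin{thm}\label{T1}
Let $\Omega\subset\R^3$ be any bounded domain with smooth boundary.
\begin{itemize}
\item[(i)] \emph{(Small mass)} There is $m_*>0$, depending only on $\Omega$, such that for each $M>0$ there are $N_*,c_*>0$ with the following property. If $(u^0,v^0)\in\X$ satisfies $\|u^0\|_{L_1}\le m_*$, $\|v^0\|_{L_1}\le M$, and $\cF(u^0,v^0)\le-N_*$, then
\begin{equation}\label{life}
t^+\le c_*\,|\cF(u^0,v^0)|^{-1/34}\,.
\end{equation}

\item[(ii)] \emph{(Arbitrary mass)} Given non-negative $\bar u,\bar v\in L_2(\Omega)$, there are $\ve,N_*,c_*>0$ such that \eqref{life} holds for all $(u^0,v^0)\in\X$ with
$$
\|u^0-\bar u\|_{L_1}+\|v^0-\bar v\|_{L_1}<\ve\,,\qquad\cF(u^0,v^0)\le-N_*\,.
$$

\item[(iii)] \emph{(Genericity)} Let $m,T>0$ and $p\in(1,6/5)$. Equip the set $\X_m$ of all $(u^0,v^0)\in\X$ with $\|u^0\|_{L_1}=m$ with the topology of $L_p(\Omega)\times H^1(\Omega)$. Then the initial values with $t^+<T$ contain an open and dense subset of $\X_m$.
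\end{itemize}
\end{thm}

In each case the density becomes unbounded as described in \eqref{alt}. The range of $p$ in (iii) is the same as in the radial theorem of \cite{Wi13}. For large mass we do not claim a criterion in terms of $\cF$ and the $L_1$-norms alone, since the threshold in (ii) depends on $(\bar u,\bar v)$. The exponent in \eqref{life} is not optimized, and our proof is specific to three dimensions.

\subsection*{The Energy--Dissipation Inequality}

We derive Theorem~\ref{T1} from a nonradial version of Winkler's inequality. For $M>0$, let $\cS_M$ be the set of all $(u,v)\in C^2(\bar\Omega)^2$ with
$$
u>0\ \text{ and }\ v\ge0\ \text{ in }\bar\Omega\,,\qquad\partial_\nu v=0\ \text{ on }\partial\Omega\,,\qquad\|u\|_{L_1},\|v\|_{L_1}\le M\,.
$$

\begin{thm}\label{T2}
There are $R_0\in(0,1]$ and $\ve_0>0$, depending only on $\Omega$, such that the following holds for every $M>0$.
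\begin{itemize}
\item[(i)] \emph{(General states)} There is $C>0$ such that
$$
-\cF(u,v)\le C\big(1+\cD(u,v)+\|v\|_{H^1}^2\big)^{34/35}\,,\qquad(u,v)\in\cS_M\,.
$$
\item[(ii)] \emph{(Small mass at one scale)} For each $R\in(0,R_0]$ there is $C>0$ such that
\begin{equation}\label{ED}
-\cF(u,v)\le C\big(1+\cD(u,v)\big)^{34/35}
\end{equation}
for all $(u,v)\in\cS_M$ satisfying
\begin{equation}\label{NC}
\sup_{x\in\R^3}\int_{\Omega\cap B_{2R}(x)}u\le\ve_0R\,.
\end{equation}
\end{itemize}
\end{thm}

The difficulty that is absent in the radial case is concentration along curves. Writing $x=(x',x_3)$, the density $u=8\ell^2(\ell^2+|x'|^2)^{-2}$ satisfies $-\Delta\log u=u$ for every $\ell>0$ and carries the mass $8\pi$ per unit length; see \cite{AP16} for related steady states in bounded domains. For such profiles, $\int u\log u$ and $\frac12\int uv$ both diverge as $\ell\to0$ and cancel to leading order. An estimate that loses a constant factor therefore cannot yield Theorem~\ref{T2}~(i).

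Our argument has two parts. We first test the force balance with the multiplier $(x-y)/|x-y|$ of Morawetz \cite{Mo68} and average over $y$ with the weight $u(y)$, as in the interaction estimates of \cite{CKSTT}. Related monotonicity formulas for the Liouville equation are used in \cite{DaL08}. The resulting bound has the wrong constant. However, it shows that at a suitable small scale $v$ is locally almost invariant in one direction, as in the analysis of harmonic maps in \cite{Li99}.

The second part is the main new step. We subtract opposite translations from the multiplier on two thin cones around this direction, which removes the tension carried by the curve. Each cone can then be estimated separately, and this gives the sharp constant. Here we use the symmetrization of the interaction term known from parabolic-elliptic systems \cite{SS01}, written as an integral over segments as in \cite{IK50}.

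Theorem~\ref{T1} is deduced from Theorem~\ref{T2} in Section~\ref{Sec2}, and Theorem~\ref{T2} is proved in Section~\ref{Sec3}.

\section{Proof of Theorem~\ref{T1}}\label{Sec2}

Let $R_0$ and $\ve_0$ be as in Theorem~\ref{T2}. For large mass we need to know that \eqref{NC} persists for a short time, no matter how singular the solution becomes. The functional used below is of a type familiar from the theory of generalized solutions, see e.g. \cite{LW17}.

\begin{prop}\label{P1}
Given non-negative $\bar u,\bar v\in L_2(\Omega)$, there are $R\in(0,R_0]$, $\ve\in(0,1)$, and $t_0>0$ with the following property. If $(u^0,v^0)\in\X$ and $\|u^0-\bar u\|_{L_1}+\|v^0-\bar v\|_{L_1}<\ve$, then $u(t)$ satisfies \eqref{NC} for $0<t<\min\{t_0,t^+\}$.
\end{prop}

\begin{proof}
Put $M:=1+\|\bar u\|_{L_1}+\|\bar v\|_{L_1}$. For $A\ge1$ define
$$
\psi(s):=\frac{As}{A+s}\,,\qquad\phi(s):=e^{-s/A}\,,\qquad I(t):=\int_\Omega\big(u-\psi(u)\phi(v)\big)\,\rd x\,.
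$$
The integrand of $I$ is non-negative. Writing $\psi=\psi(u)$ and $\phi=\phi(v)$, we obtain from \eqref{KS} that
\begin{align*}
-I'&=\int_\Omega\phi\Big[|\psi''||\nabla u|^2+\Big(\frac{2\psi'}A-u|\psi''|\Big)\nabla u\cdot\nabla v-\Big(\frac{u\psi'}A+\frac\psi{A^2}\Big)|\nabla v|^2\Big]\\
&\quad-\frac1A\int_\Omega\psi\phi\,(u-v)\,.
\end{align*}
We have $\psi\le A$, $u\psi'\le A$, $u^2|\psi''|\le2A$, and $(\psi')^2\le A|\psi''|/2$. Young's inequality thus gives
$$
I'\le4A\int_\Omega\phi|\nabla v|^2+M\,.
$$
On the other hand, \eqref{KSv} and $v\phi(v)\le A$ imply
$$
\frac{\rd}{\rd t}\int_\Omega\phi\le-\frac1{A^2}\int_\Omega\phi|\nabla v|^2+|\Omega|\,.
$$
Since $|\phi'|\le1/A$, it follows that
$$
I(t)\le I(0)+4A^2\|v(t)-v^0\|_{L_1}+(4A^3|\Omega|+M)t\,.
$$
The Neumann heat semigroup is a strongly continuous contraction semigroup on $L_1(\Omega)$. Hence
$$
\|v(t)-v^0\|_{L_1}\le\|e^{t(\Delta-1)}\bar v-\bar v\|_{L_1}+2\ve+Mt\,.
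$$
The function $(s,\sigma)\mapsto s-\psi(s)\phi(\sigma)$ is $1$-Lipschitz in each variable and is bounded by $s(s+\sigma)/A$. Therefore $I(0)\le\ve+c_1/A$ with $c_1:=\int_\Omega\bar u(\bar u+\bar v)$.

Now take $A:=R^{-3/2}$. For every $x\in\R^3$ we have
$$
\int_{\Omega\cap B_{2R}(x)}u(t)\le A|B_{2R}|+I(t)\le(34+c_1)R^{3/2}+o(1)\,,
$$
where, for fixed $R$, the last term tends to zero as $(\ve,t)\to0$, uniformly in the initial values. Choose first $R$ with $(34+c_1)R^{1/2}\le\ve_0/2$, and then $\ve$ and $t_0$ small.
\end{proof}

\subsection*{Proof of Theorem~\ref{T1}}

Set $N(t):=-\cF(u(t),v(t))$. This function is continuous on $[0,t^+)$ and nondecreasing. Suppose that \eqref{ED} holds along the solution on an interval $(0,t_1)\subset(0,t^+)$, and that $N(0)\ge2C$. Then \eqref{EI} gives $N'\ge\frac12(N/C)^{35/34}$ on this interval, whence
\begin{equation}\label{ode}
t_1\le68\,C^{35/34}N(0)^{-1/34}\,.
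\end{equation}

\noindent{\bf (i) Small mass:} Put $m_*:=\ve_0R_0$. By \eqref{mass}, the solution stays in $\cS_{\max\{M,m_*\}}$ for $t>0$ and satisfies \eqref{NC} with $R=R_0$. Thus Theorem~\ref{T2}~(ii) yields \eqref{ode} with $t_1=t^+$.\medskip

\noindent{\bf (ii) Arbitrary mass:} By Proposition~\ref{P1}, \eqref{mass}, and Theorem~\ref{T2}~(ii), estimate \eqref{ode} holds with $t_1=\min\{t_0,t^+\}$ and a constant $C$ depending only on $\Omega$, $\bar u$, and $\bar v$. If $N(0)$ is large, the right-hand side of \eqref{ode} is less than $t_0$. Hence $t_1=t^+$.\medskip

\noindent{\bf (iii) Genericity:} Let $(\bar u,\bar v)\in\X_m$. Choose $\ve,N_*,c_*$ as in (ii), and enlarge $N_*$ so that $c_*N_*^{-1/34}<T$. Then $t^+<T$ on the set
$$
O(\bar u,\bar v):=\big\{(u^0,v^0)\in\X_m\,:\,\|u^0-\bar u\|_{L_1}+\|v^0-\bar v\|_{L_1}<\ve\,,\ \cF(u^0,v^0)<-N_*\big\}\,.
$$
This set is open. Indeed, $\int uv$ is lower semicontinuous on $\X_m$ by Fatou's lemma, and the other terms of $\cF$ are continuous.

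It remains to show that $(\bar u,\bar v)$ lies in the closure of $O(\bar u,\bar v)$, since the union of these sets is then open and dense. Fix $x_0\in\Omega$, a non-negative $\varphi\in C_c^\infty(\R^3)$ with integral one, and exponents $3-3/p<\alpha<\beta<1/2$. For small $s>0$ set
$$
u_s:=(1-s^\alpha)\bar u+ms^{\alpha-3}\varphi\Big(\frac{\cdot-x_0}s\Big)\,,\qquad v_s:=\bar v+s^{-\beta}\varphi\Big(\frac{\cdot-x_0}s\Big)\,.
$$
Then $(u_s,v_s)\to(\bar u,\bar v)$ in $\X_m$ as $s\to0$, while $\int_\Omega u_sv_s\ge ms^{\alpha-\beta}\|\varphi\|_{L_2}^2\to\infty$. Hence $\cF(u_s,v_s)\to-\infty$.\qed

\section{Proof of Theorem~\ref{T2}}\label{Sec3}

The proof rests on Proposition~\ref{P2} and Proposition~\ref{P3} below. Throughout this section we fix $(u,v)\in\cS_M$ and assume, as we may, that $\cF(u,v)\le0$. We set
$$
f:=\Delta v-v+u\,,\qquad H:=\int_\Omega u\log u\,,\qquad\Lambda:=2+M+\cD(u,v)+\|v\|_{H^1}^2\,.
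$$
Constants denoted by $c$ depend only on $\Omega$, while constants denoted by $C$ may also depend on~$M$.

\subsection*{Preliminaries}

The Gagliardo--Nirenberg inequality $\|v\|_{L_2}\le c\|v\|_{H^1}^{3/5}\|v\|_{L_1}^{2/5}$ gives
\begin{equation}\label{uv}
\Big|\int_\Omega uv-\|v\|_{H^1}^2\Big|=\Big|\int_\Omega fv\Big|\le C\Lambda^{4/5}\,.
\end{equation}
Consequently,
\begin{equation}\label{F}
0\le-\cF(u,v)\le\frac12\int_\Omega uv-H+C\Lambda^{4/5}\,.
\end{equation}
Since $H\ge-|\Omega|$, we get in particular $|H|\le C\Lambda$ and $-\cF(u,v)\le C\Lambda$.\medskip

\noindent{\em Reflection at the boundary.}
Choose $R_0\in(0,1]$ so small that the $4R_0$-neighborhood of $\partial\Omega$ is a tubular neighborhood, and let $\Pi$ be its nearest point projection onto $\partial\Omega$. On $\Omega':=\{x:\mathrm{dist}(x,\Omega)<3R_0\}$ define $P(x):=x$ for $x\in\bar\Omega$ and $P(x):=2\Pi(x)-x$ otherwise. Put
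$$
J:=|\det DP|\,,\qquad a:=J\,(DP)^{-1}(DP)^{-\top}\,.
$$
On $\partial\Omega$, the exterior limit of $DP$ is an orthogonal reflection. Hence $J$ and $a$ are Lipschitz continuous on $\Omega'$, with $J=1$ and $a=I$ on $\bar\Omega$.

We denote $v\circ P$ again by $v$. It belongs to $W^2_\infty(\Omega')$ because $\partial_\nu v=0$. The functions
$$
U:=J\,(u\circ P)\,,\qquad h:=J\,\big((v+f)\circ P\big)\,,\qquad j:=\nabla U-U\nabla v
$$
then satisfy
\begin{equation}\label{ell}
-\dv(a\nabla v)=U-h\quad\text{in }\Omega'\,,
\end{equation}
and the density $\eta:=|\nabla v|^2+h^2+|j|^2/U+U$ obeys
\begin{equation}\label{eta}
\int_{\Omega'}\eta\le c\Lambda\,.
\end{equation}
We identify non-negative functions with measures, so that $U(E)=\int_EU$, and we write $\mu(E):=\int_{E\cap\Omega}u$. If $y\in\bar\Omega$, then $|P(x)-y|\le3|x-y|$, and therefore
\begin{equation}\label{refl}
U(B_s(y))\le2\mu(B_{3s}(y))\,,\qquad 0<s\le R_0\,.
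\end{equation}

\noindent{\em The stress tensor.}
For a function $w$ and a vector field $X$ set
$$
T[w]:DX:=\frac12|\nabla w|^2\dv X-\nabla w\cdot DX\,\nabla w\,.
$$
We call $X$ \emph{admissible at} $y$ if it is locally Lipschitz continuous on $\R^3\setminus\{y\}$ and satisfies $|X|+|x-y||DX|\le c$. The basic example is $\omega_y(x):=(x-y)/|x-y|$, for which
\begin{equation}\label{om}
D\omega_y=\frac{I-\omega_y\otimes\omega_y}{|x-y|}\,,\qquad\dv\omega_y=\frac2{|x-y|}\,,\qquad T[w]:D\omega_y=\frac{|\omega_y\cdot\nabla w|^2}{|x-y|}\,.
\end{equation}
The singularity at $y$ does not contribute to the integrations by parts below, as $X$ and $\nabla w$ are bounded near $y$.

Let $\Gamma(x):=(4\pi|x|)^{-1}$. Let $\varrho\ge0$ be bounded with compact support, and put $w:=\Gamma*\varrho$. If $X$ is linear or admissible, then integration by parts and symmetrization give
\begin{equation}\label{pair}
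\int_{\R^3}T[w]:DX=-\int_{\R^3}\varrho X\cdot\nabla w=\cQ(\varrho,X)\,,
\end{equation}
where
$$
\cQ(\varrho,X):=\frac1{8\pi}\iint\frac{(x-\tilde x)\cdot(X(x)-X(\tilde x))}{|x-\tilde x|^3}\,\varrho(x)\varrho(\tilde x)\,\rd x\,\rd\tilde x\,.
$$
If $X$ has compact support, the first equality in \eqref{pair} holds for every $w$ with $-\Delta w=\varrho$ near this support.

Write $x=(x',x_3)$ and $k(x):=|x'|^2/|x|^3$. Choosing $X=x$ and $X=(x',0)$ in \eqref{pair} gives
\begin{equation}\label{kern}
\int\varrho\,\big(|\cdot|^{-1}*\varrho\big)=4\pi\|\nabla w\|_{L_2}^2\,,\qquad\int\varrho\,(k*\varrho)=8\pi\|\partial_3w\|_{L_2}^2\,.
\end{equation}
Choosing $X=\omega_y$, and using Gauss' theorem and the Cauchy--Schwarz inequality on spheres, gives
\begin{equation}\label{gauss}
\cQ(\varrho,\omega_y)\ge4\pi\int_0^\infty\Big(\frac{\varrho(B_s(y))}{4\pi s}\Big)^2\frac{\rd s}s\,.
\end{equation}
Finally, suppose that $\varrho$ vanishes outside $B_s(y)$. Then $\|\varrho\|_{L_1}\le c|x-y|^2|\partial_3w(x)|$ whenever $|x-y|\ge4s$ and $x_3-y_3\ge|x-y|/2$. Integrating the square of $\partial_3w$ over this region, we obtain from \eqref{kern} that
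\begin{equation}\label{rod}
\frac{\|\varrho\|_{L_1}^2}s\le c\int\varrho\,(k*\varrho)\,.
\end{equation}

\begin{lem}\label{L1}
Let $y\in\bar\Omega$ and $0<R\le R_0$. If $X$ is admissible at $y$ and vanishes outside $B_{2R}(y)$, then
$$
\Big|\int T[v]:DX-\int U\dv X\Big|\le c\int_{B_{2R}(y)}\eta\,.
$$
\end{lem}

\begin{proof}
By the definition of $j$ we have $\int U\dv X=-\int UX\cdot\nabla v-\int j\cdot X$. Testing \eqref{ell} with $X\cdot\nabla v$ yields
\begin{align*}
\int(U-h)X\cdot\nabla v&=\int a\nabla v\cdot(DX)^\top\nabla v-\frac12\int(a\nabla v\cdot\nabla v)\dv X\\
&\quad-\frac12\int\big((X\cdot\nabla)a\big)\nabla v\cdot\nabla v\,.
\end{align*}
Since $|a-I|\le c|x-y|$, the right-hand side differs from $-\int T[v]:DX$ by at most $c\int_{B_{2R}(y)}|\nabla v|^2$. It remains to note that $|h||\nabla v|+|j|\le\eta$.
\end{proof}

\subsection*{The Radial Multiplier}

For $y\in\bar\Omega$ and $s,R\in(0,R_0]$ we introduce
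$$
\theta(y,s):=\frac{U(B_s(y))}{4\pi s}\,,\qquad V_R(y):=\int_0^R\theta(y,s)\frac{\rd s}s\,,\qquad\Psi(y,R):=\frac1R\int_{B_{2R}(y)}\eta\,,
$$
and
$$
L(y):=\frac12\log\max\Big\{1,\sup_{0<s\le R_0}\frac{\theta(y,s)}{s^2}\Big\}\,.
$$
Thus $V_R$ is a truncated potential of $U$, and $e^{-L}$ is the length scale of the density at $y$. By Fubini's theorem,
\begin{equation}\label{fub}
\int_{B_R(y)}\frac{U(x)}{|x-y|}\,\rd x=4\pi V_R(y)+\frac{U(B_R(y))}R\,.
\end{equation}

The function $e^{2L}$ is bounded by one plus the maximal function of $U$. The $L\log L$ inequality \cite[Chapter~I, \S5.2]{St70} therefore gives $\int_\Omega e^{2L}\le C(1+|H|)\le C\Lambda$. Applying Jensen's inequality to $\int_\Omega u\log(e^{2L}/u)$, we find
\begin{equation}\label{ent}
2\int_\Omega L\,\rd\mu\le H+C\log\Lambda\le C\Lambda\,.
\end{equation}
In view of \eqref{F} and \eqref{ent}, our goal is to show that $v\le4L$ up to lower order terms. The following lemma converts quadratic bounds into estimates of this form.

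\begin{lem}\label{L2}
Let $0\le\vartheta\le\theta(y,\cdot)$ on $(0,R)$, and set $W:=\int_0^R\vartheta\,\rd s/s$. If
$$
\int_0^R\vartheta^2\,\frac{\rd s}s\le\kappa W+A
$$
with $\kappa>0$ and $A\ge0$, then $W\le\kappa L(y)+A/\kappa+1$.
\end{lem}

\begin{proof}
Since $\vartheta(s)\le e^{2L}s^2$, the scales $s<e^{-L}$ contribute at most $1/2$ to $W$. The remaining scales have logarithmic measure at most $L$. If $z:=W-1/2$ is positive, the Cauchy--Schwarz inequality therefore gives $z^2\le\kappa L(z+A')$, where $A':=A/\kappa+1/2$. This implies $z\le\kappa L+A'$.
\end{proof}

\begin{lem}\label{L3}
For $y\in\bar\Omega$ and $0<R\le R_0$ we have
\begin{subequations}
\begin{align}
\int_{B_R(y)}\frac{|\omega_y\cdot\nabla v|^2}{|x-y|}\,\rd x&\le8\pi V_R(y)+c\Psi(y,R)\,,\label{M1}\\
\int_0^R\theta(y,s)^2\,\frac{\rd s}s&\le3V_R(y)+c\Psi(y,R)\,,\label{M2}\\
V_R(y)&\le3L(y)+1+c\Psi(y,R)\,,\label{M3}\\
v(y)&\le V_{R_0}(y)+c\Lambda^{1/2}\,.\label{M4}
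\end{align}
\end{subequations}
\end{lem}

\begin{proof}
Apply Lemma~\ref{L1} to $X=\zeta\omega_y$ with $\zeta:=\min\{1,(2-|x-y|/R)_+\}$. Together with \eqref{om} and \eqref{fub} this gives \eqref{M1}.

Let $\bar v(s)$ be the mean of $v$ over $\partial B_s(y)$. Integrating \eqref{ell} over $B_s(y)$ and using $|a-I|\le cs$, we obtain for $s\le R$ that
$$
|\theta(y,s)+s\bar v'(s)|\le g(s):=c\sqrt s\,\|h\|_{L_2(B_R(y))}+cs\|\nabla v\|_{L_2(\partial B_s(y))}\,.
$$
The error satisfies
$$
\int_0^Rg^2\,\frac{\rd s}s+\Big(\int_0^Rg\,\frac{\rd s}s\Big)^2\le c\int_{B_R(y)}\eta\,.
$$
Moreover, $4\pi(s\bar v')^2\le\int_{\partial B_s(y)}|\omega_y\cdot\nabla v|^2$. Hence \eqref{M2} follows from \eqref{M1} and $\theta^2\le\frac32(s\bar v')^2+3g^2$. Lemma~\ref{L2} then gives \eqref{M3}. Finally, \eqref{M4} follows from $v(y)=\bar v(R_0)-\int_0^{R_0}\bar v'\,\rd s$ and the trace inequality.
\end{proof}

Since $\Psi(y,R_0)\le c\Lambda$ by \eqref{eta}, we infer from \eqref{M3} and \eqref{ent} that
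\begin{equation}\label{rough}
V_{R_0}\le3L+c\Lambda\quad\text{in }\Omega\,,\qquad\int_\Omega V_{R_0}\,\rd\mu\le C\Lambda\,.
\end{equation}

\subsection*{The Sharp Estimate}

We now replace $3L+c\Lambda$ in \eqref{rough} by $4L+o(\Lambda)$ for most points. We put
$$
K:=\Lambda^{1/35}
$$
and assume in this subsection that $\Lambda$ exceeds a sufficiently large constant depending only on $\Omega$. We begin with a ball on which $v$ is almost invariant in one direction.

\begin{prop}\label{P2}
Let $x_0\in\bar\Omega$, $0<r\le\Lambda^{-3}$, and $B^*:=B_{8r}(x_0)$. Suppose that, for some unit vector $e$,
\begin{equation}\label{reg}
\int_{B^*}\eta\le K\Lambda\,U(B^*)\,,\qquad\int_{B^*}|e\cdot\nabla v|^2+\frac{U(B^*)^2}r\le K^6\,U(B^*)\,.
\end{equation}
Then $V_r(y)\le4L(y)+c\Lambda/K$ for all $y\in\Omega\cap B_r(x_0)$ outside a set of $\mu$-measure at most $cU(B^*)/K$.
\end{prop}

\begin{proof}
We may assume that $x_0=0$ and $e=e_3$. We rescale by replacing $v,a,U,h$ with $v(r\,\cdot)$, $a(r\,\cdot)$, $r^2U(r\,\cdot)$, $r^2h(r\,\cdot)$, and $\Omega$ with $r^{-1}\Omega$. This divides all masses by $r$. It preserves $\theta$ and the two integrals on the left-hand side in Lemma~\ref{L1}. The symbols $V_r(y)$ and $L(y)$ keep their original meaning, so that now $V_r(y)=\int_0^1\theta(y,s)\,\rd s/s$.

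Set $m:=U(B_8)$ and $b:=(I-a)\nabla v$ in the new variables. Then
$$
U=-\Delta v+h+\dv b\quad\text{in }B_8\,.
$$
Moreover, \eqref{reg} and $|a-I|\le cr$ give $m\le K^6$ and
\begin{equation}\label{resc}
\int_{B_8}|\nabla v|^2\le K\Lambda m\,,\qquad\int_{B_8}\big(h^2+|b|^2\big)\le cr^2K\Lambda m\,,\qquad\int_{B_8}|\partial_3v|^2+m^2\le K^6m\,.
\end{equation}
If $X$ is admissible at $y\in\bar\Omega\cap\bar B_1$ and vanishes outside $B_2(y)$, then Lemma~\ref{L1} and \eqref{reg} yield
\begin{equation}\label{bal}
\int T[v]:DX\le\int U\dv X+cK\Lambda rm\le\int U\dv X+c\,.
\end{equation}

\noindent{\em Passage to the Newtonian potential.}
Fix $\chi\in C_c^\infty(B_8)$ with $0\le\chi\le1$ and $\chi=1$ on $B_6$, and define
$$
\varrho:=\chi U\,,\qquad w:=\Gamma*\varrho\,,\qquad w_1:=\Gamma*(\chi h+\chi\dv b)\,,\qquad w_0:=v+w_1-w\,.
$$
The function $w_0$ is harmonic in $B_6$, and $\varrho=\chi h+\chi\dv(b-\nabla v)$. The energy estimate for the Poisson equation, interior estimates for harmonic functions, and \eqref{resc} imply
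\begin{equation}\label{w}
\|\nabla w_1\|_{L_2}^2\le cr^2K\Lambda m\,,\qquad\|\nabla w\|_{L_2}^2+\|\nabla w_0\|_{L_\infty(B_3)}^2\le cK\Lambda m\,.
\end{equation}

To estimate $\partial_3w$, let $\psi\in C_c^\infty(B_{10})$ and $\varphi:=\Gamma*\psi$. Then $\|\varphi\|_{H^2(B_8)}+\|\varphi\|_{L_\infty}\le c\|\psi\|_{L_2}$, and
\begin{align*}
\int\psi\,\partial_3w&=\int U\varphi\,\partial_3\chi-\int U\partial_3(\chi\varphi)\\
&=\int U\varphi\,\partial_3\chi-\int\partial_3v\,\Delta(\chi\varphi)-\int h\,\partial_3(\chi\varphi)+\int b\cdot\nabla\partial_3(\chi\varphi)\,.
\end{align*}
By duality and \eqref{resc}, this gives $\|\partial_3w\|_{L_2(B_{10})}^2\le cK^6m$. Outside $B_{10}$ we have $|\nabla w|\le cm|x|^{-2}$. Recalling \eqref{kern}, we conclude that
\begin{equation}\label{two}
\int\varrho\,\big(|\cdot|^{-1}*\varrho\big)\le cK\Lambda m\,,\qquad\int\varrho\,(k*\varrho)\le cK^6m\,.
\end{equation}

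\noindent{\em Good centers.}
Let $G$ be the set of all $y\in\bar\Omega\cap\bar B_1$ such that
\begin{equation}\label{good}
(|\cdot|^{-1}*\varrho)(y)\le K^2\Lambda\,,\qquad(k*\varrho)(y)\le K^7\,,\qquad\sup_{s>0}\frac{\varrho(B_s(y))}s\le K^7\,.
\end{equation}
The set $G$ is compact, because $\varrho$ is continuous. We claim that
\begin{equation}\label{Gc}
\varrho\big((\bar\Omega\cap\bar B_1)\setminus G\big)\le cm/K\,.
\end{equation}
For the first two conditions this follows from \eqref{two} and Chebyshev's inequality. By Besicovitch's covering theorem, the points violating the third condition are covered by balls $A_i$ of radii $s_i$ with bounded overlap and $\varrho(A_i)>K^7s_i$. Applying \eqref{rod} to $\varrho\mathbf 1_{A_i}$ and using $k\ge0$, we get
$$
\sum_i\varrho(A_i)\le K^{-7}\sum_i\frac{\varrho(A_i)^2}{s_i}\le cK^{-7}\int\varrho\,(k*\varrho)\le\frac{cm}K\,.
$$
This proves \eqref{Gc}. In particular, we may assume that $G\neq\emptyset$.

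Next we show that the potentials of $\varrho\mathbf 1_G$ are bounded everywhere:
\begin{equation}\label{maxp}
\int_G\frac{\varrho(y)}{|\xi-y|}\,\rd y\le2K^2\Lambda\,,\qquad\int_G\big(1+k(\xi-y)\big)\varrho(y)\,\rd y\le cK^7\,,\qquad\xi\in\R^3\,.
\end{equation}
We follow the usual proof of the maximum principle for potentials, see \cite{La72}. Let $y_*\in G$ be a point nearest to $\xi$, and put $s:=|\xi-y_*|$. For $y\in G$ we have $|\xi-y|\ge\max\{s,|y_*-y|/2\}$. This gives the first bound, as well as
$$
k(\xi-y)\le16\,k(y_*-y)+\frac{2s^2}{\max\{s,|y_*-y|/2\}^3}\,.
$$
Integrate with respect to $\varrho(y)\,\rd y$ and use \eqref{good} at $y_*$, summing the last term over dyadic annuli. Since $m\le K^6$, the second bound follows.\medskip

\noindent{\em The multiplier.}
Fix $y\in G$ and write $\omega:=\omega_y=(\omega',\omega_3)$. Set $\delta:=K^{-5}$ and $\lambda:=(1-\delta^2)^{-1}\in(1,2]$, and define
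$$
Y:=\omega-\max\big\{-1,\min\{1,\lambda\omega_3\}\big\}\,e_3\,,\qquad\zeta:=\min\big\{1,(2-|x-y|)_+\big\}\,,\qquad X:=\zeta Y\,.
$$
The field $X$ is admissible at $y$ with a constant independent of $\delta$. Moreover, $|Y'|\le1$ and $|Y_3|\le\delta^2$. Where $|\omega_3|>1-\delta^2$ we have $DY=D\omega$, and this matrix is positive semidefinite.

In the region $|\omega_3|<1-\delta^2$ we have $|\omega'|\ge\delta$ and
$$
DY=D\omega-\lambda\,e_3\otimes\nabla\omega_3\,,\qquad\nabla\omega_3=\frac{e_3-\omega_3\omega}{|x-y|}\,.
$$
For a unit vector $d=(d',d_3)$ we compute there
\begin{align*}
|x-y|\,d\cdot DY\,d&=|d'|^2-(\omega'\cdot d')^2-(\lambda-1)|\omega'|^2d_3^2-(2-\lambda)\,\omega_3d_3\,\omega'\cdot d'\\
&\ge-|\omega'|^2\Big(2\delta^2+\frac{|d'|}\delta\Big)\,.
\end{align*}
Note that $|\omega'|^2/|x-y|=k(x-y)$ and $|d'|/\delta\le\delta^2+\delta^{-4}|d'|^2$. The cutoff contributes the term $(\nabla\zeta\cdot d)(Y\cdot d)$, whose modulus is at most $|d'|+\delta^2$. Introducing the convex sets
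$$
\cC_\pm:=\{x\in B_1(y)\,:\,\pm\omega_3>1-\delta^2\}\,,
$$
we thus obtain, for almost every $x$ and every unit vector $d$,
\begin{equation}\label{DX}
d\cdot DX\,d\ge\mathbf 1_{\cC_+\cup\,\cC_-}\,d\cdot D\omega\,d-c\big(1+k(x-y)\big)\big(\delta^2+\delta^{-4}|d'|^2\big)\,.
\end{equation}
Since $\partial_3\omega_3\ge0$, we also have $\dv X\le2|x-y|^{-1}+c$. Hence, by \eqref{fub},
\begin{equation}\label{press}
\int U\dv X\le8\pi V_r(y)+cm\,.
\end{equation}

\noindent{\em The lower bound for the interaction.}
Given $x\ne\tilde x$, put $d:=(x-\tilde x)/|x-\tilde x|$ and $\xi_t:=\tilde x+t(x-\tilde x)$. For almost every pair,
$$
\frac{(x-\tilde x)\cdot(X(x)-X(\tilde x))}{|x-\tilde x|^3}=\frac1{|x-\tilde x|}\int_0^1d\cdot DX(\xi_t)\,d\,\,\rd t\,.
$$
We insert \eqref{DX}. If both points lie in $\cC_+$, or both in $\cC_-$, then so does the whole segment, and we keep the first term on the right of \eqref{DX}. For all other pairs we drop this non-negative term. Since $|d'|^2/|x-\tilde x|=k(x-\tilde x)$, it follows that
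$$
\cQ(\varrho,X)\ge\cQ(\varrho\mathbf 1_{\cC_+},\omega)+\cQ(\varrho\mathbf 1_{\cC_-},\omega)-\cR_1(y)\,,
$$
where
$$
\cR_1(y):=c\iint\Big(\frac{\delta^2}{|x-\tilde x|}+\frac{k(x-\tilde x)}{\delta^4}\Big)\int_0^1\big(1+k(\xi_t-y)\big)\,\rd t\;\varrho(x)\varrho(\tilde x)\,\rd x\,\rd\tilde x\,.
$$
Define $\vartheta_\pm(s):=\varrho(\cC_\pm\cap B_s(y))/(4\pi s)$ and $\vartheta:=\vartheta_++\vartheta_-$. Applying \eqref{gauss} to each cone and using $\vartheta_+^2+\vartheta_-^2\ge\vartheta^2/2$, we arrive at
\begin{equation}\label{low}
\cQ(\varrho,X)\ge2\pi\int_0^1\vartheta^2\,\frac{\rd s}s-\cR_1(y)\,.
\end{equation}

\noindent{\em The upper bound for the interaction.}
The function $v+w_1=w+w_0$ solves $-\Delta(v+w_1)=\varrho$ near the support of $X$. Therefore \eqref{pair} gives
$$
\cQ(\varrho,X)=\int T[v+w_1]:DX+\int\varrho X\cdot\nabla w_0\,.
$$
By \eqref{w}, the last integral is at most $cm(K\Lambda m)^{1/2}\le cK^{27}$. Using \eqref{bal} and \eqref{press}, and recalling that $\Lambda/K=K^{34}$, we deduce
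\begin{equation}\label{up}
\cQ(\varrho,X)\le8\pi V_r(y)+\frac{c\Lambda}K+\cR_2(y)\,,
\end{equation}
where
$$
\cR_2(y):=c\int_{B_3}\frac{|\nabla w_1|\big(|\nabla v|+|\nabla w_1|\big)}{|x-y|}\,\rd x\,.
$$

\noindent{\em Conclusion.}
We integrate the two remainders over $y\in G$. By Fubini's theorem, \eqref{maxp}, \eqref{two}, \eqref{w}, and \eqref{resc},
$$
\int_G(\cR_1+\cR_2)\,\varrho\le cK^7\big(\delta^2K\Lambda m+\delta^{-4}K^6m\big)+cK^2\Lambda\cdot rK\Lambda m\le cK^{33}m\,.
$$
Hence $\cR_1(y)+\cR_2(y)\le K^{34}=\Lambda/K$ for all $y\in G$ outside a set of $\varrho$-measure at most $cm/K$. For these $y$, estimates \eqref{low} and \eqref{up} give
$$
\int_0^1\vartheta^2\,\frac{\rd s}s\le4V_r(y)+\frac{c\Lambda}K\,.
$$
Let $W:=\int_0^1\vartheta\,\rd s/s$. On $B_1(y)\setminus(\cC_+\cup\cC_-)$ we have $|x-y|^{-1}\le\delta^{-2}k(x-y)$, so that \eqref{good} implies
$$
0\le V_r(y)-W\le\delta^{-2}(k*\varrho)(y)\le K^{17}\,.
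$$
Lemma~\ref{L2}, applied in the original variables with $\kappa=4$, now shows that $W\le4L(y)+c\Lambda/K$. The same bound follows for $V_r(y)$. In view of \eqref{Gc}, the proof is complete.
\end{proof}

The next proposition produces the required direction at most points where it is needed.

\begin{prop}\label{P3}
We have $V_{R_0}(y)\le4L(y)+c\Lambda/K$ for all $y\in\Omega$ outside a set of $\mu$-measure at most $C/K$.
\end{prop}

\begin{proof}
Let $G_0:=\{y\in\Omega:L(y)\le K\Lambda\}$. Then $\mu(\Omega\setminus G_0)\le C/K$ by \eqref{ent}. For $y\in G_0$ we infer from \eqref{M2} and \eqref{rough} that
\begin{equation}\label{th2}
\int_0^{R_0}\theta(y,s)^2\,\frac{\rd s}s\le cK\Lambda\,,\qquad\sup_{s\le R_0/2}\theta(y,s)^2\le cK\Lambda\,.
\end{equation}
The second bound follows from the first because $\theta(y,\cdot)\ge\theta(y,s)/2$ on $[s,2s]$.\medskip

\noindent{\em Choice of the scale.}
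For $0<R\le R_0/8$ put
$$
Z(R):=\int_\Omega\Big[\frac1R\int_{B_{8R}(y)}|\omega_y\cdot\nabla v|^2\,\rd x+\theta\big(y,32R\Lambda^{-2}\big)\Big]\,\rd\mu(y)\,.
$$
By Fubini's theorem, \eqref{M1}, and \eqref{rough} we have $\int_0^{R_0/8}Z(R)\,\rd R/R\le C\Lambda$. Hence there is a radius $R$ with
\begin{equation}\label{scale}
\Lambda^{-1}e^{-\Lambda/K^3}\le R\le\Lambda^{-1}\,,\qquad Z(R)\le CK^3\,.
\end{equation}
Set $r:=R\Lambda^{-2}$. Then $r\le\Lambda^{-3}$ and $\log(1/r)\le c\Lambda/K^3$. The Cauchy--Schwarz inequality and \eqref{th2} thus give
\begin{equation}\label{top}
V_{R_0}(y)\le V_r(y)+c\Lambda/K\,,\qquad y\in G_0\,.
\end{equation}
It remains to estimate $V_r$.\medskip

\noindent{\em Points with little mass nearby.}
If $y\in B_{2R}(x)$, then $B_{2R}(x)\subset B_{4R}(y)$. Fubini's theorem therefore yields
$$
\int_\Omega\frac{\eta(B_{2R}(y))}{\mu(B_{4R}(y))}\,\rd\mu(y)\le\int_{\Omega'}\eta\le c\Lambda\,.
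$$
So $\eta(B_{2R}(y))\le K\Lambda\,\mu(B_{4R}(y))$ outside a set of $\mu$-measure at most $c/K$. If such a point also satisfies $\mu(B_{4R}(y))\le R/K^2$, then $\Psi(y,R)\le\Lambda/K$. In this case \eqref{M3} gives
$$
V_r(y)\le V_R(y)\le3L(y)+c\Lambda/K\,.
$$

\noindent{\em The remaining points.}
Let $G_1:=\{y\in G_0:\mu(B_{4R}(y))>R/K^2\}$, and let $\{x_i\}$ be a maximal $r$-separated subset of $G_1$. The balls $B_r(x_i)$ cover $G_1$, and the balls $B_{24r}(x_i)$ have bounded overlap. Put $B_i^*:=B_{8r}(x_i)$, and let $e^i$ be a unit vector that minimizes $\int_{B_i^*}|e\cdot\nabla v|^2$.

By \eqref{th2} we have $\mu(B_{R/\Lambda}(x_i))\le cR(K/\Lambda)^{1/2}\le R/(2K^2)$. Hence the annulus $A_i:=B_{4R}(x_i)\setminus B_{R/\Lambda}(x_i)$ satisfies $\mu(A_i)\ge R/(2K^2)$. For $y\in A_i$ we have $B_i^*\subset B_{8R}(y)$ and $|\omega_y-\omega_y(x_i)|\le16/\Lambda$ on $B_i^*$. We compare $e^i$ with $\omega_y(x_i)$ and average over $y\in A_i$ to obtain
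$$
\int_{B_i^*}|e^i\cdot\nabla v|^2\le\frac{4K^2}R\int_{A_i}\int_{B_i^*}|\omega_y\cdot\nabla v|^2\,\rd x\,\rd\mu(y)+\frac c{\Lambda^2}\int_{B_i^*}|\nabla v|^2\,.
$$
Furthermore, \eqref{refl} and the inclusion $B_i^*\subset B_{32r}(y)$ for $y\in B_{24r}(x_i)$ imply
$$
\frac{U(B_i^*)^2}r\le c\int_{B_{24r}(x_i)}\theta(y,32r)\,\rd\mu(y)\,.
$$
Summing over $i$ and using \eqref{scale} and \eqref{eta}, we find
$$
\sum_i\Big[\int_{B_i^*}|e^i\cdot\nabla v|^2+\frac{U(B_i^*)^2}r\Big]\le CK^5\,,\qquad\sum_i\int_{B_i^*}\eta\le c\Lambda\,.
$$
Consequently, the sum of $U(B_i^*)$ over those $i$ for which \eqref{reg} fails with $e=e^i$ is at most $C/K$. To all other balls we apply Proposition~\ref{P2}. Since $\sum_iU(B_i^*)\le C$, we obtain $V_r\le4L+c\Lambda/K$ on $G_1$ outside a set of $\mu$-measure at most $C/K$. Together with the previous step and \eqref{top}, this proves the assertion.
\end{proof}

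\subsection*{Proof of Theorem~\ref{T2}}

\noindent{\bf (i) General states:} Since $-\cF(u,v)\le C\Lambda$, we may assume that $\Lambda$ is large. We have $V_{R_0}-4L\le c\Lambda$ everywhere in $\Omega$ by \eqref{rough}. Proposition~\ref{P3} and \eqref{M4} therefore give
$$
\int_\Omega(v-4L)\,\rd\mu\le\frac{C\Lambda}K+C\Lambda^{1/2}\le C\Lambda^{34/35}\,.
$$
Combining this with \eqref{F} and \eqref{ent}, we conclude that
$$
-\cF(u,v)\le\frac12\int_\Omega(v-4L)\,\rd\mu+C\log\Lambda+C\Lambda^{4/5}\le C\Lambda^{34/35}\,.
$$

\noindent{\bf (ii) Small mass at one scale:} Assume \eqref{NC}, and allow $C$ to depend on $R$ as well. By Fubini's theorem and \eqref{eta},
$$
\int_\Omega\Psi(y,R)\,\rd\mu(y)\le\frac1R\int_{\Omega'}\eta(x)\,\mu(B_{2R}(x))\,\rd x\le c\,\ve_0\Lambda\,.
$$
Since $V_{R_0}\le V_R+C$, estimates \eqref{M4}, \eqref{M3}, and \eqref{ent} imply
$$
\int_\Omega uv\le\frac32H+c\,\ve_0\Lambda+C\Lambda^{1/2}\,.
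$$
On the other hand, $H\le\frac12\int_\Omega uv+C\Lambda^{4/5}$ by \eqref{F}. Using also \eqref{uv}, we deduce that
$$
\|v\|_{H^1}^2\le c_0\ve_0\Lambda+C\Lambda^{4/5}
$$
with a constant $c_0$ that depends only on $\Omega$. Choose $\ve_0:=1/(2c_0)$. The definition of $\Lambda$ and Young's inequality then give $\Lambda\le C(1+\cD(u,v))$, and \eqref{ED} follows from (i).\qed

\end{document}
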